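\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}{Problem}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newenvironment{Restate}[1]{\par\medskip\noindent{\bf Theorem~\ref{#1}.}\ \it}{\par\medskip}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\CZ}{\mathcal{Z}}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[$\CZ$-Compactifications of Pseudo-Collars]{A Controlled Plus Construction and $\CZ$-Compactifications of Pseudo-Collars on High-Dimensional Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
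Chapman and Siebenmann compactify a Hilbert cube manifold by making a pseudo-collar converge to a $\CZ$-set at infinity. We determine exactly when this can be done for a manifold of dimension $n\ge6$ with compact boundary. One condition must be added to theirs, and it involves only the fundamental group at infinity: a growth rate attached to the derived series of its perfect kernels, which we call \emph{drift}, must tend to zero. The main step is a controlled form of the plus construction, with a constant depending only on $n$.

Drift also constrains arbitrary $\CZ$-compactifications of pseudo-collars. It always satisfies a boundedness condition, and for an explicit family of fundamental groups at infinity its vanishing is equivalent to $\CZ$-compactifiability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

This paper is about adding a boundary to a pseudo-collar. We prove a controlled version of the manifold plus construction. We then use it to decide when a high-dimensional manifold has a pseudo-collar that converges to a $\CZ$-set at infinity.

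Manifolds are PL, so smooth manifolds are included, and their boundaries are compact, possibly empty. The manifolds to be compactified are one-ended. A \emph{clean} neighborhood of infinity is a connected codimension-0 submanifold which is closed as a subset, misses the boundary, and has relatively compact complement. It is a \emph{homotopy collar} if it deformation retracts to its own boundary, and a \emph{pseudo-collar} if it also contains arbitrarily small homotopy collars \cite{G1}.

The region between two nested homotopy collars is a \emph{1-sided h-cobordism}: a compact cobordism $(W,M,M_-)$ for which $M\hookrightarrow W$ is a homotopy equivalence. It is a \emph{1-sided s-cobordism} if this equivalence is simple. By duality, $\pi_1M_-\to\pi_1W$ is onto and has perfect kernel, which we call the \emph{kernel} of $W$.

A \emph{$\CZ$-compactification} of $V$ is a compact metric ANR $\overline V=V\sqcup Z$, with $V$ open, which admits a homotopy starting at the identity and carrying $\overline V$ into $V$ at all positive times. Chapman and Siebenmann \cite{CS} showed that a Hilbert cube manifold has one if and only if it is inward tame and two $K$-theoretic obstructions, $\sigma_\infty$ and $\tau_\infty$, vanish. They first build a pseudo-collar and then turn it into an inverse mapping telescope. Guilbault and Tinsley \cite{GT3} found the finite-dimensional version of the first step. The second step is the subject of the following problem; see \cite{G3}, \cite[\S1]{Rolland} and \cite[Question 2]{Gu1}.

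\begin{Problem}[Compactifying a Pseudo-Collar]
When does a high-dimensional pseudo-collar admit a $\CZ$-compactification? Is $\tau_\infty=0$ enough?
\end{Problem}

Earlier work:
\begin{itemize}
\item For stable fundamental group at infinity, Siebenmann's thesis \cite{Siebenmann} supplies a manifold boundary.
\item The Chapman--Siebenmann conditions do not suffice for polyhedra \cite{G2}, but do after multiplying by a cube \cite{Ferry}. For a high-dimensional manifold, one interval is enough \cite{GG}. Gu \cite{Gu2} removes the interval under extra hypotheses on the compactified product. He also constructs $\CZ$-compactifiable open manifolds that are not pseudo-collarable.
\item Daverman and Tinsley \cite{DT1} realize a plus construction by an acyclic map of manifolds when the kernel is the normal closure of a finitely generated perfect group. They treat some further kernels in \cite{DT2}. This is the closest precedent for Theorem~\ref{thmcontrol}.
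\item Rolland \cite{Rolland} reverses the plus construction to build uncountably many pseudo-collars with the same boundary.
\end{itemize}

We give a name to the kind of compactification that Chapman and Siebenmann produce.

\begin{Definition}
A $\CZ$-compactification $\overline V$ is \textbf{telescopic} if there is a cofinal sequence of clean neighborhoods of infinity $N_j$, with strong deformation retractions of $N_j$ onto $\partial N_j$, such that the diameters in $\overline V$ of their tracks tend uniformly to $0$.
\end{Definition}

The new invariant measures how far one must travel, per step, to push a perfect group down the derived series. We write $K^{(m)}$ for the $m$th derived subgroup of $K$.

\begin{Definition}\label{defdrift}
Let $\psi:G\twoheadrightarrow H$, where $H$ has a word metric. Let $P\le\ker\psi$ be a perfect normal subgroup of $G$, normally generated by a finite set $X$. Put
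\[
P(r)=\langle\, gxg^{-1} : x\in X,\ |\psi(g)|\le r\,\rangle,\qquad
\varrho(m)=\min\{r : X\subset P(r)^{(m)}\}.
\]
The \textbf{drift} of $P$ over $H$ is $\dr(P;H)=\lim_{m\to\infty}\varrho(m)/m$.

A \textbf{perfect tower} is a sequence $G_0\twoheadleftarrow G_1\twoheadleftarrow\cdots$ of finitely presented groups with perfect kernels $P_j=\ker(G_j\to G_{j-1})$. It has \textbf{vanishing drift} if
\[
\lim_{j\to\infty}\dr(P_j;G_i)=0\quad\text{for every } i.
\]
\end{Definition}

The drift exists and is independent of $X$ (Lemma~\ref{lemdrift}). Vanishing drift does not depend on the word metrics. In the geometry, drift enters through the following objects.

\begin{Definition}\label{defsystem}
Let $\Gamma$ be a finite directed graph in which the edges leaving each vertex $x$ are listed as $e_1,\dots,e_{2g(x)}$, with $g(x)\ge1$. A \textbf{commutator system} in a space $Y$ is a map $\gamma:\Gamma\to Y$ together with elements $\lambda_x\in\pi_1(Y,\gamma(x))$ such that
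\begin{equation}\label{eqsystem}
\lambda_x=\prod_{i=1}^{g(x)}[\lambda(e_{2i-1}),\lambda(e_{2i})].
\end{equation}
Here $\lambda(e)=\gamma(e)\lambda_z\gamma(e)^{-1}$ for an edge $e$ ending at $z$. The system \textbf{carries} the normal closure of the $\lambda_x$.
\end{Definition}

Our main results are the following.

\begin{Theorem}[Controlled 1-Sided s-Cobordisms]\label{thmcontrol}
For each $n\ge6$ there is a constant $C_n$ with the following property. Let $(W^n,M,M_-)$ be a 1-sided s-cobordism and $f:M\to B$ a map to a metric space. Suppose the kernel of $W$ is carried by a commutator system $\gamma:\Gamma\to M_-$, and that $\gamma$ is homotopic in $W$ to a map $\gamma_0:\Gamma\to M$ with $\diam f\gamma_0(e)<\epsilon$ for every edge $e$. Then there is a strong deformation retraction of $W$ onto $M$, ending at a retraction $r$, whose tracks have $fr$-images of diameter less than $C_n\epsilon$.

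Moreover, let $\theta:\Theta\to M_-$ and $\theta_0:\Theta\to M$ be maps of a finite graph that are homotopic in $W$. Then we may arrange that $r\theta'=\theta_0$ for some $\theta'$ homotopic to $\theta$ in $M_-$.
\end{Theorem}

\begin{Theorem}[Characterization of Telescopic $\CZ$-Compactifiability]\label{thmmain}
A manifold $V^n$, $n\ge6$, admits a telescopic $\CZ$-compactification if and only if
\begin{enumerate}
\item $V$ is inward tame,
\item its fundamental group at infinity is pro-isomorphic to a perfect tower with vanishing drift,
\item $\sigma_\infty(V)=0$, and
\item $\tau_\infty(V)=0$.
\end{enumerate}
In that case the $\CZ$-boundary can be taken to be an inverse limit of closed $(n-1)$-manifolds.
\end{Theorem}

Thus the higher homotopy groups of the end, and surgery theory, contribute no obstruction. The simplest case is the one closest to \cite{DT1}.

\begin{Corollary}\label{corperfect}
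Suppose the fundamental group at infinity of $V^n$, $n\ge6$, is represented by a perfect tower whose kernels are generated by finitely generated perfect subgroups. Then $V$ is $\CZ$-compactifiable if and only if it satisfies \textup{(1)}, \textup{(3)} and \textup{(4)}. In particular, the pseudo-collars of \cite[Theorem 1.2]{Rolland} are all $\CZ$-compactifiable.
\end{Corollary}

Drift is not an artifact of the telescopic requirement. Let $\phi$ be the endomorphism of the free group $\langle a,b\rangle$ with $\phi(a)=[a,b]$ and $\phi(b)=[a,b^{-1}]$. Given positive integers $d_1,d_2,\dots$, let $\phi$ act on each pair $a_l,b_l$ and put
\begin{equation}\label{eqtower}
G_j=\langle\, t,\ a_l,b_l\ (l\le j)\mid t^{-1}a_lt=\phi^{d_l}(a_l),\ \ t^{-1}b_lt=\phi^{d_l}(b_l)\,\rangle .
\end{equation}
Killing $a_j$ and $b_j$ maps $G_j$ onto $G_{j-1}$, and this gives a perfect tower.

\begin{Theorem}[Drift and Arbitrary $\CZ$-Compactifications]\label{thmsharp}
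\
\begin{enumerate}
\item[(a)] If a pseudo-collar with tower $(G_j)$ has any $\CZ$-compactification, then for every $i$ the numbers $\dr(\ker(G_j\to G_i);G_i)$, $j>i$, are bounded.
\item[(b)] For each $n\ge6$, every tower \eqref{eqtower} is the fundamental group at infinity of an inward tame open $n$-manifold. Every such manifold is pseudo-collarable and has $\tau_\infty=0$. It is $\CZ$-compactifiable if and only if $d_j\to\infty$.
\end{enumerate}
\end{Theorem}

The groups \eqref{eqtower} have no nontrivial finitely generated perfect subgroups, so the compactifications in (b) lie beyond Corollary~\ref{corperfect}.

We do not characterize all $\CZ$-compactifiable manifolds. Gu's examples have no telescopic compactification. For non-telescopic compactifications of a general pseudo-collar, a gap remains between condition (2) and Theorem~\ref{thmsharp}(a).

\section{A Handlebody Model for the Controlled Plus Construction}\label{seccontrol}

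In this section we prove Theorem~\ref{thmcontrol}. We present $W$ as a collar on $M$ with finitely many balls attached, glued to one another along Bing doubles. We then repeatedly replace the balls by their own Bing doubles until all attaching regions are small. The use of spun Bing doubles to represent commutators goes back to work on the double suspension problem \cite{Edwards,Cannon}. Here the process stops after finitely many steps and must not lose control as the number of steps grows.

We use two known theorems.

\begin{Theorem}[Plus Construction; {\cite[\S11.1]{FQ}, \cite[Theorem 4.1]{GT4}}]\label{thmplus}
Let $M_-$ be a closed connected manifold of dimension at least $5$, and let $P$ be a perfect, finitely normally generated, normal subgroup of $\pi_1M_-$. There is a 1-sided s-cobordism $(W,M,M_-)$ with kernel $P$, unique up to homeomorphism rel $M_-$.
\end{Theorem}

\begin{Theorem}[Radial Engulfing; \cite{Bing2,Wright}]\label{thmengulf}
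Let $O$ be an $m$-manifold without boundary, $U\subset O$ open, and $\mathcal X$ a family of subsets of $O$. Suppose that every polyhedron of dimension at most $m-3$ can be homotoped into $U$, keeping fixed any given closed subset already in $U$, with each track in a member of $\mathcal X$. Then for each compact polyhedron $L$ of dimension at most $m-3$ there is a compactly supported ambient isotopy $e_t$ with $L\subset e_1(U)$. Its nonconstant tracks can be kept arbitrarily near unions of $c(m)$ members of $\mathcal X$, where $c(m)$ depends only on $m$.
\end{Theorem}

\begin{Definition}
A \textbf{bisection} of a ball or sphere is a decomposition into two halves which is PL homeomorphic to the decomposition by a central hyperplane. The \textbf{double} of a half consists of two copies of it, glued along its intersection with the other half. The double is again a ball or sphere, and it folds onto the half.

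A \textbf{doubling scheme} on a sphere $S$ bisects $S$, replaces it by the doubles of its two halves, and repeats this finitely many times on the resulting spheres. It ends with finitely many spheres, each with a composite \textbf{folding map} to $S$.
\end{Definition}

The next lemma is a form of Bing's shrinking argument \cite{Bing1}, in the spun version used by Edwards \cite{Edwards}.

\begin{Lemma}\label{lemshrink}
For every $m\ge0$ and $\eta>0$ there is a doubling scheme on $S^m$ all of whose folding maps have images of diameter less than $\eta$.
\end{Lemma}

\begin{proof}
We induct on $m$; for $m=0$ one bisection suffices. Let $m\ge1$. It is enough to show that, for disjoint closed subsets $U,U'$ of an $m$-sphere $S$, some scheme has no image meeting both. Indeed, there are finitely many such pairs in $S^m$ such that every set of diameter at least $\eta$ meets both members of one of them. We treat these pairs in succession, pulling them back by the folding maps.

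Regard $S$ as the suspension of $S^{m-1}$ and suspend a fine scheme on $S^{m-1}$. Each resulting sphere is a suspension in which no level meets the preimages of both $U$ and $U'$. After enlarging these preimages, we are reduced to the following case: $U$ and $U'$ consist of $c+1$ disjoint bands of latitude, belonging alternately to the two sets, and the first and last bands are polar balls. We induct on $c$, the case $c=0$ being trivial.

Write $S=\Omega_1\cup(S^{m-1}\times[1,2])\cup\Omega_2$. Here the balls $\Omega_1,\Omega_2$ contain the first and last bands in their interiors, and the other bands lie in $S^{m-1}\times(1,2)$. Bisect $S^{m-1}$ into $L_1,L_2$, and bisect $S$ into the balls $S_i=\Omega_i\cup(L_i\times[1,2])$. The half $S_1$ misses the last band. The level $L_1\times1$ doubles to a sphere cutting the double of $S_1$ into two balls. One contains the two copies of the first band. In the other, the middle bands reappear concentrically and in the same order. After enlarging again, we have the same configuration with $c-1$ in place of $c$. The half $S_2$ is symmetric.
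\end{proof}

Let $\BD$ denote the 2-disk.

\begin{Definition}
Let $D$ be a bisected ball. Enlarge its halves across a bicollar to overlapping balls $D_1^+,D_2^+$. In $\Int\BD$ choose $g$ disjoint crosses, the $i$th consisting of arcs $I_{2i-1},I_{2i}$ that cross once. Reading the subscript of $D^+$ modulo $2$, put
\[
\beta_\nu=(D_\nu^+\times\partial I_\nu)\cup(\operatorname{Fr}D_\nu^+\times I_\nu),\qquad 1\le\nu\le2g,
\]
where $\operatorname{Fr}$ is the frontier in $D$. The $\beta_\nu$ are disjoint, properly embedded balls in $D\times\BD$, and each is a copy of the double of a half. A family of thin product neighborhoods $\beta_\nu\times\BD$ is a \textbf{Bing pattern} of genus $g$. So is its image under an isotopy of $D\times\BD$ preserving $\partial D\times\BD$.
\end{Definition}

Any two patterns of the same genus are isotopic. By shrinking the bicollar, the crosses and the neighborhoods, we can make each inclusion $\beta_\nu\times\BD\to D\times\BD$ as close as we like to the folding map into $D\times0$. We then call the pattern \emph{thin}.

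\begin{Lemma}\label{lempattern}
\textup{(a)} Each $\beta_\nu\times\BD$ is homotopic in $D\times\BD$, rel $\partial\beta_\nu\times\BD$, into $\partial D\times\BD$.

\textup{(b)} The closed complement $Q$ of the pattern is a ball with $2g$ 1-handles. Its fundamental group is free on meridians $u_\nu$ of the $\beta_\nu$, and the loop $\partial\BD$ represents $\prod_i[u_{2i-1},u_{2i}]$.
\end{Lemma}

\begin{proof}
For (a), $\beta_\nu\times\BD$ misses $v\times\BD$ for some $v\in\Int D$; push radially away from $v$. For (b), the picture is the product of a cube with the picture for $\dim D=1$. That picture consists of $g$ clasps placed side by side. A clasp is a trivial 2-string tangle, and the circle around it is a commutator of free meridional generators.
\end{proof}

From now on $n\ge6$ is fixed.

\begin{Definition}
A \textbf{sheet} is an $(n-2)$-ball $D$ with finitely many disjoint $(n-3)$-balls in $\partial D$, called \textbf{caps}. One cap is the \textbf{root}, and the others are \textbf{leaves}. The \textbf{block} of the sheet is $D\times\BD$, and a \textbf{thick cap} is a cap times $\BD$. The \textbf{floor} of the block is the part of $\partial D\times\BD$ not over the interiors of the caps.

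A \textbf{network} $E$ is built from finitely many blocks, with a Bing pattern in each thick root. The thick leaves are matched bijectively with the components of these patterns, and glued to them by product homeomorphisms. We say that each leaf is \textbf{planted} in a root, which may belong to the same sheet. The \textbf{floor} $F$ of $E$ is the union of the floors of its blocks. The \textbf{roof} $R$ is the closure of $\partial E-F$.
\end{Definition}

The \emph{graph} $\Gamma$ of a network has a vertex for each sheet, and an edge from $x$ to $z$ for each leaf of $z$ planted in the root of $x$. Give the edges length $1$. The floors of adjacent blocks meet, and we embed $\Gamma$ in $F$ accordingly. Since $E$ consists of balls glued along balls, it strong deformation retracts to $\Gamma$ with each block staying in itself. Let $p:E\to\Gamma$ be the resulting retraction.

\begin{Lemma}\label{lemretract}
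A network strong deformation retracts onto its floor in such a way that each block stays within the blocks at distance at most $2$ from it.
\end{Lemma}

\begin{proof}
Let $S$ be the union of $F$ and the thick roots. Then $E$ is obtained from $S$ by attaching the blocks along the sets $\partial D\times\BD$. By Lemma~\ref{lempattern}(a), homotope the attaching map on each thick leaf into $F$, within the thick root where it is planted. Let $E^*$ be the space built with the new attaching maps.

The standard equivalences $u:E\to E^*$ and $v:E^*\to E$, and the homotopy $vu\simeq\mathrm{id}$, are fixed on $S$. They keep each block within itself and the thick roots where its leaves are planted. In $E^*$ every thick root is a free face of its block. Pushing in from these faces gives a strong deformation retraction $c_t$ of $E^*$ onto $F$ preserving each block. Follow the homotopy $\mathrm{id}\simeq vu$ by $vc_tu$.
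\end{proof}

Given an embedding of $F$ in a closed $(n-1)$-manifold $M$, put
\[
W(E)=(M\times[0,1])\cup_{F\times1}E,
\]
and identify $M$ with $M\times0$. The components of $E$ have free fundamental groups, so the equivalence $F\hookrightarrow E$ is simple. Hence $W(E)$ is a 1-sided s-cobordism on $M$.

\begin{Lemma}\label{lemmodel}
Let $W$, $\gamma$ and $\theta$ be as in Theorem~\ref{thmcontrol}, with $\theta$ an embedding. Then $W\cong W(E)$ rel $M$ for a network $E$ with graph $\Gamma$. Under this identification, $\Gamma\hookrightarrow F$ is homotopic to $\gamma$ in $W$, and $\theta(\Theta)\subset(M-F)\times1$.
\end{Lemma}

\begin{proof}
Build a network with graph $\Gamma$, using a pattern of genus $g(x)$ at $x$. Its roof is the union of the sets $D_x\times\partial\BD$ and the pattern complements $Q_x$, glued along copies of $(\text{cap})\times\partial\BD$. So $R$ has a handle decomposition with indices at most $2$. By Lemma~\ref{lempattern}(b), it is homotopy equivalent to the complex obtained from $\Gamma$ by attaching a loop at each vertex and a 2-cell for each relation \eqref{eqsystem}. In particular $H^2(R;\BZ/2)=0$, and the commutator system defines a map $R\to M_-$. The inclusion $R\to E\simeq\Gamma$ kills the attached loops and is the identity on $\Gamma$.

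Reflecting a leaf before planting it changes the orientation behavior along the corresponding edge. The attached loops are products of commutators. We may therefore assume that $R\to M_-$ preserves $w_1$, and embed the 0- and 1-handles of $R$. Since $n-1\ge5$, the cores of the 2-handles embed disjointly by general position. The obstructions to extending over the 2-handles form a 2-cochain with values in $\pi_1SO(n-3)=\BZ/2$. Retwisting the 1-handles changes it by an arbitrary coboundary, so it can be made zero. Thus $R$ embeds in $M_-$, realizing $\gamma$ and the $\lambda_x$ up to homotopy. By general position it misses $\theta(\Theta)$.

Put $M'=(M_--\Int R)\cup F$. The cobordism $W(E)$ built on $M'$ has other boundary $M_-$. It can equally be described as a collar on $M_-$ with $E$ attached along $R$. By van Kampen's theorem, its kernel is the normal closure of the $\lambda_x$. Theorem~\ref{thmplus} identifies it with $W$ rel $M_-$, and we use this homeomorphism to identify $M'$ with $M$.
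\end{proof}

We now describe the basic move. A \emph{wall} in a sheet $D$ is a properly embedded $(n-3)$-ball that misses the caps and cuts $D$ into two balls. Suppose disjoint walls $\sigma_1,\dots,\sigma_k$ cut off disjoint balls $D_1,\dots,D_k$, leaving a ball $D_0$ that contains the root and no leaf. Bisect $D_0$ so as to bisect the root and each $\sigma_i$. Take an associated Bing pattern in $D_0\times\BD$, and isotope it near the root so that it extends the pattern already there.

\begin{Lemma}[Doubling Move]\label{lemmove}
Let $E'$ be obtained from $E$ by replacing $D_0\times\BD$ with this pattern. Then $E'$ is a network. There is a homeomorphism $W(E)\cong W(E')$ which is the identity on $M$ and outside a small neighborhood of $D_0\times\BD$.
\end{Lemma}

\begin{proof}
Each $D_i$, $i\ge1$, becomes a sheet with root $\sigma_i$, and the pattern meets $\sigma_i\times\BD$ in a Bing pattern. Each ball $\beta_\nu$ is joined onto the sheet whose leaf was planted at its end in the old root. It contributes to that sheet one new leaf planted in each $\sigma_i$. This is the network structure.

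The pair consisting of $D_0\times\BD$ and its pattern is homeomorphic to the product of $[0,1]$ with the thick root and its pattern. So the deleted region is $Q\times[0,1]$, where $Q$ is the complement of the pattern in the thick root. Its intersection with $\partial W(E)$ is
\[
(Q\times0)\ \cup\ (\text{root}\times\partial\BD\times[0,1]),
\]
and it meets $W(E')$ in the rest of its boundary. Hence $W(E)$ is $W(E')$ with an exterior collar attached along a compact codimension-0 piece of its upper boundary.
\end{proof}

\begin{Restate}{thmcontrol}
A commutator system for the kernel of $W$ with $\epsilon$-small edges yields a $C_n\epsilon$-controlled strong deformation retraction of $W$ onto $M$. The retraction can be prescribed on a finite graph.
\end{Restate}

\begin{proof}
Make $\theta$ an embedding and write $W=W(E)$ by Lemma~\ref{lemmodel}. By the \emph{size} of a subset of $M$ we mean the diameter of its $f$-image. Moving $F$ by an isotopy of $M$ does not change $W(E)$ rel $M$.

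\smallskip
\emph{Step 1: positioning the graphs.} Homotopic embeddings of a graph in $M$ are ambient isotopic. So we may assume that the embedding $\Gamma\sqcup\Theta\to M$ is as close as we like to $\gamma_0\sqcup\theta_0$. Then each edge of $\Gamma$ has size less than $\epsilon$. Let $O$ be the union of $F$ with a thin open collar, disjoint from $\Theta$, and extend $p$ over $O$ along the collar lines. Steps 2--4 take place over $O$.

\smallskip
\emph{Step 2: shrinking the heads.} In each sheet choose a wall $\sigma$ with all the caps on one side. Call that side the \emph{head} and the other side the \emph{tail}. Let $K\subset F$ be the union of the parts of the floors that lie over the heads.

The floor of a head collapses to the sets $\partial(\text{cap})\times\BD$ together with arcs joining them. Those belonging to leaves lie inside those belonging to roots. Each $\partial(\text{root})\times\BD$ in turn collapses to $\partial(\text{root})\times0$ together with segments reaching the ends of the arcs. Thus $K$ collapses to a polyhedron $L$ of dimension $n-4=\dim M-3$, in two stages, each taking place within single floors. By regular neighborhood theory, $K$ can be isotoped into any neighborhood of $L$ while its $p$-coordinate changes by a universally bounded amount.

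Let $U$ be an open regular neighborhood of $\Gamma$ so thin that $f$ and $fp$ are $\epsilon$-close on $U$. Compose the deformation of $E$ onto $\Gamma$ with the retraction of Lemma~\ref{lemretract}. This shows that $O$ strong deformation retracts to $\Gamma$ with tracks of universally bounded $p$-diameter. By first collapsing $U$ to $\Gamma$, we may assume that $U$ stays in $U$. The homotopy can then be stopped on any closed subset of $U$.

So Theorem~\ref{thmengulf} applies, with $\mathcal X$ the $p$-preimages of balls of a fixed radius. Shrink $K$ into $e_1(U)$ and then apply $e_1^{-1}$. This carries $K$ into $U$ and changes its $p$-coordinate by an amount bounded in terms of $n$. After moving $F$ in this way, the floor of every head has size less than $\delta=c\epsilon$, where $c$ depends only on $n$.

Write each tail as $\sigma\times[0,1]$, with $\sigma\times0$ the wall and with $\sigma\times1$ a ball in $\partial D$ so small that $\sigma\times1\times0$ has size less than $\delta$.

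\smallskip
\emph{Step 3: making the tails narrow.} A \emph{round} is the following operation. From each sheet cut off a thin collar of every leaf, and let $D_0$ be what remains. Choose a bisection of $\partial\sigma$. Extend it over $\sigma$ by coning, over the tail as a product, and over the rest of $D_0$, by the disk theorem, so that it bisects the root and the new walls. Take the pattern to be thin, and a product with $[0,1]$, over the tail. The sets $D_0\times\BD$ are disjoint, so we can apply Lemma~\ref{lemmove} to all of them at once.

Each new sheet is the union of a thin collar of an old leaf with a ball $\beta_\nu$ inside the block where that leaf was planted. It again has a head and a tail. The new tail is $\sigma'\times[0,1]$, where $\sigma'\subset\sigma\times\BD$ is the double of a half of $\sigma$. The floor of the new head lies in the floor of the old head, apart from a collar as thin as we please. So \emph{heads still have floors of size less than $\delta$}, however many rounds we perform.

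Apply Lemma~\ref{lemshrink} to the original spheres $\partial\sigma$, and extend the schemes to a common positive depth. Perform the corresponding rounds, each with sufficiently thin patterns. Then every final $\partial\sigma'\times\BD$ has arbitrarily small image in the original $\partial\sigma\times\BD$. By uniform continuity of $f$, we may assume that all the sets
\[
\partial\sigma'\times\{s\}\times\BD\quad(0\le s\le1)\qquad\text{and}\qquad\sigma'\times1\times\BD
\]
have size less than $\delta$. Choose $q$ so that, in every tail, the floor over each interval $[(i-1)/q,i/q]$ has size less than $2\delta$.

\smallskip
\emph{Step 4: making the tails short.} Call all the present sheets \emph{active}. For $i=q,q-1,\dots,2$, perform a round on the active sheets, with arbitrary bisections and with one change: also cut off from $D_0$ the end of the tail over $[(i-1)/q,i/q]$. That end becomes a sheet of its own, which we call \emph{frozen}. The other new sheets are active.

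After this round an active sheet has a tail over $[0,(i-1)/q]$. The tail ends in a leaf planted in a frozen root, and the next round, if there is one, cuts off that leaf with the next end. Thus leaves of frozen sheets are planted only in frozen roots, and later rounds do not change frozen sheets. Over each subinterval, the floor of a new tail lies in the floor of an old tail.

At the end, frozen floors have size less than $2\delta$. An active floor consists of the floor of a head and one piece of a tail, so it has size less than $3\delta$.

\smallskip
\emph{Step 5: the deformation.} Deform the final network onto its floor by Lemma~\ref{lemretract}, and then deform $M\times[0,1]$ onto $M$. The $r$-image of a track starting in a block lies in the floors at distance at most $4$ from that block. So it has size less than $27\delta$. All other tracks have constant $r$-image.

Let $\theta'$ be the embedding of $\Theta$ in $(M-O)\times1$. Then $r\theta'$ is the approximation to $\theta_0$ chosen in Step 1. By the estimated homotopy extension property, a correspondingly small homotopy of $r$ rel $M$ makes $r\theta'=\theta_0$. Append this homotopy to the deformation. We may take $C_n=28c$.
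\end{proof}

\section{Some Preliminaries to Compactifying Pseudo-Collars}

A manifold is \emph{inward tame} if its clean neighborhoods of infinity are finitely dominated. Their Wall obstructions then define $\sigma_\infty$. Their fundamental groups, based along a proper ray, form an inverse sequence, whose pro-isomorphism class is the \emph{fundamental group at infinity}.

For a pseudo-collar $N$ we write $N=N_0\supset N_1\supset\cdots$ for a cofinal sequence of homotopy collars, $M_j=\partial N_j$, and $(W_j,M_{j-1},M_j)$ for the regions between them. The groups $G_j=\pi_1M_j=\pi_1N_j$ form a perfect tower, the \emph{tower} of the pseudo-collar. The obstruction $\tau_\infty$ is the class of $(\tau(W_j,M_{j-1}))_j$ in $\varprojlim^1\Wh(G_j)$. See \cite{G3} for more on these notions.

\begin{Theorem}[Guilbault--Tinsley \cite{GT3}]\label{thmGT}
For $n\ge6$, $V^n$ is pseudo-collarable if and only if it is inward tame, its fundamental group at infinity is pro-isomorphic to a perfect tower, and $\sigma_\infty(V)=0$.
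\end{Theorem}

\begin{Theorem}[Chapman--Siebenmann \cite{CS}; see \cite{G3}]\label{thmCS}
A $\CZ$-compactifiable manifold is inward tame and has $\sigma_\infty=0$ and $\tau_\infty=0$.
\end{Theorem}

Condition (2) of Theorem~\ref{thmmain} concerns a particular tower, so we need to realize that tower geometrically.

\begin{Lemma}\label{lemrealize}
Let $V^n$, $n\ge6$, satisfy \textup{(1)}, \textup{(3)} and \textup{(4)}, and let its fundamental group at infinity be pro-isomorphic to a perfect tower $(H_j)$. Then $V$ has a neighborhood of infinity in common with a stack of 1-sided s-cobordisms whose tower is $(H_j)$.
\end{Lemma}

\begin{proof}
Theorem~\ref{thmGT} gives a pseudo-collar, with tower $(G_j)$. By (4), there are $\xi_j\in\Wh(G_j)$ such that $\tau(W_j,M_{j-1})$ is $\xi_{j-1}$ minus the image of $\xi_j$. Embed an h-cobordism on $M_j$ with torsion $\xi_j$ in an outward collar of $M_j$, and replace $M_j$ by its other end. By the composition formula, every $W_j$ is now a 1-sided s-cobordism.

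Suppose the map $\pi_1M_-\to\pi_1W$ of a 1-sided s-cobordism factors as two surjections with perfect kernels through a finitely presented group $H$. Performing the two plus constructions in turn gives $W$ again, by uniqueness. So $W$ splits into two 1-sided s-cobordisms along a cross-section with group $H$.

The pro-isomorphism gives a sequence $G_{i_1}\leftarrow H_{j_1}\leftarrow G_{i_2}\leftarrow H_{j_2}\leftarrow\cdots$ in which the composite of two consecutive maps is a bonding map. Each map is therefore onto, and its kernel is the image of a perfect kernel. So we can insert cross-sections for the $H_{j_k}$, forget the old cross-sections, and then insert the omitted $H_j$ with $j>j_1$. Finitely many plus constructions supply the initial terms.
\end{proof}

We also need some local properties of an arbitrary $\CZ$-compactification $\overline N=N\sqcup Z$ of a pseudo-collar. Note that $\overline N_j=N_j\sqcup Z$ is a $\CZ$-compactification of $N_j$, so $\pi_1\overline N_j=G_j$. Use rational \v Cech cohomology, and twist homology by the orientation character. For compact $L\subset\overline N$, Alexander--Lefschetz duality and the $\CZ$-set property turn the sequence of the pair $(L,L\cap Z)$ into a natural exact sequence
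\begin{equation}\label{eqdual}
H^k(L)\longrightarrow H^k(L\cap Z)\longrightarrow H_{n-k-1}\bigl(\overline N,(\overline N-L)\cup\partial N\bigr).
\end{equation}
We only use sets $L$ that are polyhedral near $\partial N$. The same sequence holds in covering spaces of $\overline N$. The following is a standard argument from the theory of generalized manifolds.

\begin{Lemma}\label{lemboundary}
\textup{(a)} If $A,A'\subset Z$ are compact and $A\subset\Int_ZA'$, then $H^k(A')\to H^k(A)$ has finite rank.

\textup{(b)} $Z$ is a locally connected continuum, and $\pi_1Z\to G_j$ is onto for every $j$.
\end{Lemma}

\begin{proof}
Choose compact sets $L\subset L'\subset L''$, each in the interior of the next, with $A\subset L$ and $L''\cap Z\subset A'$. Since $\overline N$ is a compact ANR, each of the two restrictions has finite rank on both outer terms of \eqref{eqdual}. By exactness, their composite has finite rank on the middle term. This proves (a).

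For $k=0$, (a) says that $A$ meets only finitely many components of $A'$. So $Z$ is locally connected. It is connected because $N$ has one end. Every element of $G_j$ is represented by a loop in $\overline N_k$ for arbitrarily large $k$. As $Z$ is uniformly locally path connected, such a loop is close to a loop in $Z$. Close loops are homotopic in the ANR $\overline N_j$.
\end{proof}

\section{Some Algebraic Lemmas}

Keep the notation of Definition~\ref{defdrift}.

\begin{Lemma}\label{lemdrift}
The limit $\dr(P;H)$ exists and does not depend on $X$. It is $0$ if $P$ is generated by finitely generated perfect subgroups.
\end{Lemma}

\begin{proof}
Each $\varrho(m)$ is finite because $P=\bigcup P(r)$ is perfect. Conjugating the inclusion $X\subset P(\varrho(m))^{(m)}$ gives $P(r)\subset P(r+\varrho(m))^{(m)}$. Hence $\varrho$ is subadditive, and the limit exists. Changing $X$ shifts the filtration $P(r)$ by a bounded amount, so the same inclusion shows that $\varrho$ changes by a bounded amount. In the last case, $X$ lies in a finitely generated perfect subgroup, which lies in some $P(r)$. Then $\varrho\le r$.
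\end{proof}

\begin{Lemma}\label{lemfine}
Let $Y$ be a connected complex with $\pi_1Y=G$, and let $T$ be a wedge of circles of length $1$, one for each generator of $H$. Suppose $\dr(P;H)<\epsilon$. Then there are a commutator system $\gamma:\Gamma\to Y$ carrying $P$ and a map $\kappa:\Gamma\to T$, taking each edge to a path of length less than $\epsilon$, such that $\gamma$ and $\kappa$ become homotopic in $K(H,1)$.
\end{Lemma}

\begin{proof}
Take $X$ nonempty and closed under inversion, and choose $m\ge1$ with $r=\varrho(m)<\epsilon m$. For $x\in X$, the relation $x\in P(r)^{(m)}$ is recorded by a finite rooted tree whose terminal vertices all have height $m$. The root is labeled $x$. The label of each nonterminal vertex is a product of commutators of the labels of its children, taken in pairs. Each terminal label is written as a nonempty product of elements $gx'g^{-1}$ with $x'\in X$ and $|\psi(g)|\le r$.

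For each pair $\alpha=(g,x')$ that occurs, and for each pair $\alpha=(1,x')$, take a copy $\Gamma_\alpha$ of the tree of $x'$, directed away from its root. If a terminal vertex has label $\prod_k g_kx_kg_k^{-1}$, join it, for each $k$ in order, to all vertices of height $1$ in $\Gamma_{(g_k,x_k)}$. This defines $\Gamma$. Let $\gamma$ send all the trees to the base point, and the edges entering $\Gamma_{(g,x')}$ to loops representing $g$. The labels satisfy \eqref{eqsystem} and normally generate $P$.

For $\alpha=(g,x')$, choose a loop $\omega_\alpha:[0,1]\to T$ of constant speed at most $r$ representing $\psi(g)$. Let $\kappa$ send the vertices of height $h$ in $\Gamma_\alpha$ to $\omega_\alpha(h/m)$, and the edges ending at them to $\omega_\alpha|[(h-1)/m,h/m]$. This is consistent because terminal vertices go to the base point. Each edge has length at most $r/m$. Sliding all vertices of $\Gamma_\alpha$ forward to $\omega_\alpha(1)$ shows that $\kappa\simeq\gamma$ in $K(H,1)$.
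\end{proof}

Now consider the groups \eqref{eqtower}. The elements $\phi(a),\phi(b)$ do not commute, so $\phi$ is injective. Thus $G_j$ is an ascending HNN extension of the free group $A_1*\cdots*A_j$, where $A_l=\langle a_l,b_l\rangle$. The kernel of $G_j\to G_0=\langle t\rangle$ is the locally free group
\[
K_1*\cdots*K_j,\qquad\text{where}\quad K_l=\bigcup_e t^eA_lt^{-e}
\]
is an increasing union.

\begin{Lemma}\label{lemexample}
For $e\ge0$ we have $A_l\subset(t^eA_lt^{-e})^{(d_le)}$. If $a_l\in(t^eA_lt^{-e})^{(m)}$, then $m\le2d_le$. The tower \eqref{eqtower} has vanishing drift if $d_j\to\infty$.
\end{Lemma}

\begin{proof}
For $x\in A_l$ we have $t^{-e}xt^e=\phi^{d_le}(x)\in A_l^{(d_le)}$. This gives the first assertion. With $t$ among the generators of $G_i$, it also gives $\dr(P_j;G_i)\le1/d_j$, and hence the last assertion.

The word $\phi^{d_le}(a_l)$ is nontrivial and has length at most $4^{d_le}$. By the Magnus expansion, a nontrivial word in the $k$th term of the lower central series of a free group has length at least $k$. The $m$th derived subgroup lies in the $2^m$th term. Hence $2^m\le4^{d_le}$.
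\end{proof}

\section{Manifold Topology}

We first prove that control bounds drift. This is a quantitative form of the duality argument that makes the kernels perfect; compare \cite{G1,GT2}.

\begin{Proposition}\label{propnecessary}
Let $\overline N$ be a $\CZ$-compactification of a pseudo-collar, and let $P=\ker(\pi_1N_1\to\pi_1N)$. Let $f:\overline N\to B$ be a $\pi_1$-surjective map to a compact connected polyhedron with a length metric. Suppose $N$ strong deformation retracts onto $\partial N$ so that the $f$-images of the tracks lift to sets of diameter less than $\epsilon$ in $\widetilde B$. Then $\dr(P;\pi_1B)\le3\mu\epsilon$, where $\mu$ depends only on $B$ and the word metric.
\end{Proposition}

\begin{proof}
Let $C_k$ be the closure of $N-N_k$. Choose $N_2,N_3,\dots$ so sparse that the deformation keeps $C_k$ in $C_{k+1}$. Let $\widetilde N$ be the universal cover, and use tildes for preimages in it. Then $\pi_1\widetilde N_1=P$.

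Let $\rho(y)$ be the distance of $\widetilde f(y)$ from a base point of $\widetilde B$, and put $O_s=\{y\in\widetilde N:\rho(y)<s\}$. Let $K(s,k)$ be the normal subgroup of $P$ generated by the loops in $\widetilde N_k\cap O_s$ that contract in $O_s$. Let $X$ be a finite set normally generating $P$ in $\pi_1N_1$. Let $\mu$ be a multiplicative constant for the quasi-isometry between $\widetilde B$ and $\pi_1B$.

\begin{Claim}
There is an $s_0$ with $X\subset K(s_0,k)$ for all $k$.
\end{Claim}

By Lemma~\ref{lemboundary}, each $x\in X$ is represented by a loop in $Z$. Its lift bounds a disk in the universal cover of $\overline N$. Choose $s_0$ larger than all values of $\rho$ on these disks. Pushing the disks slightly off the preimage of $Z$ puts their boundaries in any given $\widetilde N_k$.

\begin{Claim}
There is a $c$ with $K(s,1)\subset P(\mu s+c)$ for all $s$.
\end{Claim}

Build a $K(\pi_1N,1)$ from $M_1$ by attaching 2-cells along $X$ and then higher cells. The pair $(\overline N,\overline N_1)$ maps to a pair $(J,M_1)$, with $J$ a finite subcomplex, inducing the natural isomorphisms on $\pi_1$. Map a null-homotopy in $O_s$ into $\widetilde J$ and push it off the higher cells. By cocompactness, the only attached 2-cells it meets correspond to elements $gxg^{-1}$ with $|\psi(g)|\le\mu s+c$. The claim follows because $P(r)$ is normal in $P$.

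\begin{Claim}
$K(s,k+1)\subset K(s+3\epsilon,k)^{(1)}$.
\end{Claim}

Let $\Psi$ be the lifted deformation. Choose $u:\widetilde N\to[0,1]$ equal to $1$ where $\rho\le s+\epsilon$ and to $0$ where $\rho\ge s+2\epsilon$. Put $h_t(y)=\Psi(y,tu(y))$ and $O=O_{s+3\epsilon}$. Then $h$ preserves $O$ and fixes its complement. It restricts to a proper homotopy of $O\cap\widetilde C_k$ in $O\cap\widetilde C_{k+1}$. Also, the image of $h_1$ misses $O_s-\partial\widetilde N$.

Let a loop $\ell$ in $\widetilde N_{k+1}$ bound a disk in $O_s$. We may assume the disk misses $\partial\widetilde N$. Lift it to the universal cover $Y$ of the component of $O$ containing it. Let $Y_k$ and $Y^k$ be the parts of $Y$ over $C_k$ and $N_k$. With integer coefficients, Lefschetz duality identifies the map $H_2(Y,Y^{k+1})\to H_2(Y,Y^k)$ with the restriction
\[
H_c^{n-2}(Y_{k+1},\partial Y)\longrightarrow H_c^{n-2}(Y_k,\partial Y).
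\]
The class of the disk is dual to a cocycle with compact support over $O_s-\partial\widetilde N$. The inclusion $Y_k\to Y_{k+1}$ is properly homotopic rel $\partial Y$ to a lift of $h_1$, which misses that support. So the disk is zero in $H_2(Y,Y^k)$, and the lift of $\ell$ is null-homologous in $Y^k$. It is therefore a product of commutators of loops in $Y^k$. These project to loops in $\widetilde N_k$ that contract in $O$. This proves the claim.

\smallskip
Together the claims give
\[
X\subset K(s_0,m+1)\subset K(s_0+3\epsilon m,1)^{(m)}\subset P\bigl(\mu(s_0+3\epsilon m)+c\bigr)^{(m)}
\]
for every $m$, and the proposition follows.
\end{proof}

\begin{Restate}{thmmain}
A manifold $V^n$, $n\ge6$, has a telescopic $\CZ$-compactification if and only if it is inward tame, its fundamental group at infinity is represented by a perfect tower with vanishing drift, and $\sigma_\infty(V)$ and $\tau_\infty(V)$ vanish.
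\end{Restate}

\begin{proof}
($\Rightarrow$) Theorem~\ref{thmCS} gives (1), (3) and (4). The neighborhoods $N_j$ in the definition of a telescopic compactification, taken nested, form a pseudo-collar. Fix $i$ and a deformation retraction $f:\overline N_i\to M_i$. By uniform continuity, the tracks of the deformation of $N_{j-1}$ have $f$-images whose lifts have diameter less than $\epsilon_j$, with $\epsilon_j\to0$. Proposition~\ref{propnecessary}, applied to $N_{j-1}\supset N_j$, gives $\dr(P_j;G_i)\le3\mu\epsilon_j\to0$.

($\Leftarrow$) By Lemma~\ref{lemrealize}, it suffices to compactify a stack $N=W_1\cup W_2\cup\cdots$ of 1-sided s-cobordisms whose tower has vanishing drift. The drift hypothesis makes the system for $W_j$ small over a much earlier cross-section. We will use the last part of Theorem~\ref{thmcontrol} to lift it through the intervening cobordisms.

Choose $\pi_1$-surjective maps $\theta_i:T_i\to M_i$ from finite wedges of circles. Choose maps $T_i\to T_{i-1}$ covering the bonding homomorphisms. By Lemma~\ref{lemfine} and a diagonal choice, there are integers $l(j)<j$ with $l(j)\to\infty$, commutator systems $\gamma_j:\Gamma_j\to M_j$ carrying $P_j$, and maps $\kappa_j:\Gamma_j\to T_{l(j)}$ such that:
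\begin{itemize}
\item $\theta_{l(j)}\kappa_j$ is homotopic to $\gamma_j$ in $N_{l(j)}$;
\item for each fixed $i$, the largest diameter of the image in $T_i$ of an edge of $\Gamma_j$ tends to $0$ as $j\to\infty$.
\end{itemize}

Put $C_0=M_0$ and $C_i=W_1\cup\cdots\cup W_i$. Give $C_i$ a metric bounded by $2^{-i}$, and give products of these spaces the sum metric. Inductively we construct deformation retractions of $W_i$, ending at maps $r_i:W_i\to M_{i-1}$. We also construct maps $\gamma_j^i:\Gamma_j\to M_i$, for $l(j)\le i<j$, which are homotopic to $\gamma_j$ in $N_i$. Each $\theta_i$ may be changed by a homotopy at stage $i$. After that stage we set $\gamma_j^i=\theta_i\kappa_j$ for those $j$ with $l(j)=i$.

At stage $i\ge1$, apply Theorem~\ref{thmcontrol} to $W_i$ with the system $\gamma_i$ and with $\gamma_i^{i-1}$ as its representative in $M_{i-1}$. Use the control map
\[
f_i:M_{i-1}\longrightarrow\prod_{k<i}C_k
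\]
whose coordinates are the composites of the retractions already chosen. Let $\epsilon_i$ be $1/i$ plus the largest diameter of the $f_i\gamma_i^{i-1}$-image of an edge. For $\Theta$ take the disjoint union of $T_i$ and the $\Gamma_j$ with $l(j)<i<j$. This graph is finite because $l(j)\to\infty$. We obtain $r_i$, $\theta_i$ and the $\gamma_j^i$, such that
\[
r_i\theta_i=\theta_{i-1}\circ(T_i\to T_{i-1})\qquad\text{and}\qquad r_i\gamma_j^i=\gamma_j^{i-1}.
\]

By these equations, for $k\le l(j)$ the $k$th coordinate of $f_j\gamma_j^{j-1}$ is the composite $\Gamma_j\to T_k\xrightarrow{\theta_k}M_k$. Hence $\epsilon_j\to0$.

Extend each $r_j$ and its deformation by the identity over $C_{j-1}$, and put
\[
\overline N=\varprojlim(C_j,r_j)=N\sqcup Z,\qquad Z=\varprojlim(M_j,r_j|M_j).
\]
Since $r_j(W_j)=M_{j-1}$, the manifold $N$ embeds as an open subset. The projection $p_j:\overline N\to C_j\subset\overline N$ moves points at most $2^{-j}$. The constant in Theorem~\ref{thmcontrol} does not depend on $j$, so the tracks of the $j$th deformation have diameters in $\overline N$ tending to $0$.

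Define a homotopy of $\overline N$ as follows. At time $0$ it is the identity. During $[2^{-j},2^{-j+1}]$ it is $p_j$ followed by the $j$th deformation. The two estimates show that it is continuous. At positive times it has image in $N$. So $\overline N$ is an ANR, by Hanner's domination criterion, and is a $\CZ$-compactification. During $[0,2^{-j}]$ the homotopy restricts to a strong deformation retraction of $N_j$ onto $M_j$, with track diameters tending to $0$. Thus $\overline N$ is telescopic.
\end{proof}

Corollary~\ref{corperfect} follows from this theorem, Theorem~\ref{thmCS} and Lemma~\ref{lemdrift}. Rolland's examples qualify because they are stacks of 1-sided s-cobordisms with finitely generated perfect kernels.

\begin{Restate}{thmsharp}
\textup{(a)} In a $\CZ$-compactifiable pseudo-collar, the kernels of $G_j\to G_i$ have bounded drift over each fixed $G_i$. \textup{(b)} Each tower \eqref{eqtower} is realized by inward tame open $n$-manifolds, $n\ge6$. These are pseudo-collarable with $\tau_\infty=0$, and are $\CZ$-compactifiable if and only if $d_j\to\infty$.
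\end{Restate}

\begin{proof}
(a) Push $\overline N_i$ off $Z$ rel $M_i$, and then deform $N_i$ onto $M_i$. Let $f:\overline N_i\to M_i$ be the end of this deformation. By compactness, the $f$-images of its tracks have lifts of bounded diameter. Apply Proposition~\ref{propnecessary} to $N_i\supset N_j$.

\smallskip
(b) For existence we use the idea of Rolland's construction \cite{Rolland}. Start with $M_0=S^1\times S^{n-2}$. Given $M_{j-1}$, let $J$ be obtained from it by attaching two 1-cells and two 2-cells according to \eqref{eqtower}. Then $J$ retracts to $M_{j-1}$ by killing $a_j,b_j$, and the chain complex of $(J,M_{j-1})$ over $\BZ G_{j-1}$ is contractible. By general position, the retraction gives an embedding of $J$ in $M_{j-1}\times[0,1)$ extending $M_{j-1}\times0$.

Let $W_j$ be the closed complement in $M_{j-1}\times[0,1]$ of a regular neighborhood of $J$, and let $M_j$ be its new boundary. The added cells have codimension at least $4$, so $\pi_1M_j=G_j$ and $\pi_1W_j=G_{j-1}$. By excision and duality, $H_*(W_j,M_{j-1}\times1;\BZ G_{j-1})=0$. So $W_j$ is a 1-sided h-cobordism. Stack these and cap off $M_0$ with $S^1\times D^{n-1}$.

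Now let $V$ be any inward tame $n$-manifold with this fundamental group at infinity. The $G_j$ are HNN extensions of free groups, so $\Wh(G_j)$ and $\widetilde K_0(\BZ G_j)$ vanish \cite{Waldhausen}. Hence $V$ satisfies (3) and (4), and is pseudo-collarable. If $d_j\to\infty$, it is $\CZ$-compactifiable by Lemma~\ref{lemexample} and Theorem~\ref{thmmain}.

Suppose instead that $d_l=d$ for infinitely many $l$, and that $V$ is $\CZ$-compactifiable. By Lemma~\ref{lemrealize}, a pseudo-collar $N$ with tower \eqref{eqtower} has a $\CZ$-compactification $\overline N=N\sqcup Z$. Its universal cover is infinite cyclic. On it choose a proper real function $\rho$ with $\rho(ty)=\rho(y)+1$, and let $\widetilde Z$ be the preimage of $Z$.

First, \emph{every class in $H^1(\widetilde Z)$ vanishes on every loop}. To see this, consider \eqref{eqdual} in the cover, with $k=1$. Restriction from a sufficiently large compact set to a given one is zero on the first term, because the cover is a simply connected ANR. It is zero on the last term, because the cover deforms to the preimage of $\partial N$ with bounded tracks. Two such restrictions are zero on the middle term. So the class vanishes on every compact set.

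Fix an integer $q>2d$. By Lemma~\ref{lemboundary}(a), there is a common bound $b$, for $s\in\{0,\frac1q,\dots,\frac{q-1}q\}$, on the ranks of the maps
\begin{equation}\label{eqrank}
H^1\bigl(\widetilde Z\cap\rho^{-1}[s+\tfrac1{4q},s+\tfrac3{4q}]\bigr)\longrightarrow H^1\bigl(\widetilde Z\cap\rho^{-1}(s+\tfrac1{2q})\bigr).
\end{equation}
Choose $j$ so that more than $qb$ indices $l\le j$ have $d_l=d$.

By Lemma~\ref{lemboundary}(b), some loop in $Z$ represents $t\in G_j$. Lift it to a line in $\widetilde Z$. Let $Z_s$ be the component of $\widetilde Z\cap\{\rho<s\}$ containing the negative end of this line. Let $\Lambda(s)$ be the image of $\pi_1Z_s$ in $K_1*\cdots*K_j$, with base point moved along the line. These groups increase with $s$, their union is the whole free product, and $\Lambda(s+1)=t\Lambda(s)t^{-1}$.

The classifying map from $Z$ to the mapping torus $K(G_j,1)$ lifts to a map carrying $Z_0$ into one half of the infinite cyclic cover. Hence $\Lambda(0)\subset t^c(A_1*\cdots*A_j)t^{-c}$ for some $c$. So the groups $\Lambda_l(s)=\Lambda(s)\cap K_l$ are free, and $\Lambda_l(m)\subset t^{m+c}A_lt^{-m-c}$ for integers $m$.

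Let $d_l=d$, and choose an integer $c'$ with $a_l\in\Lambda_l(c')$. Suppose that
\begin{equation}\label{eqfast}
\Lambda_l(s)\subset\Lambda_l(s+\tfrac1q)^{(1)}
\end{equation}
for all $s\in\frac1q\BZ$. Then $a_l\in\Lambda_l(c'+m)^{(qm)}$ for all $m$. Lemma~\ref{lemexample} gives $qm\le2d(m+c+c')$, which is false for large $m$. So \eqref{eqfast} fails for some $s$, which by periodicity we may take in $[0,1)$. By the choice of $j$, it fails at the same $s$ for $b+1$ different indices $l$.

By the Kurosh subgroup theorem, the free product of the groups $\Lambda_l(s+\frac1q)$ is a free factor of $\Lambda(s+\frac1q)$. Each of these groups is free. So for each of our $b+1$ indices there is a homomorphism $\chi_l:\Lambda(s+\frac1q)\to\BZ$ which is nonzero on $\Lambda_l(s)$ and zero on the other factors. The $\chi_l$ are linearly independent on $\Lambda(s)$.

They define infinite cyclic coverings of $Z_{s+1/q}$, and hence \v Cech classes on it. Extend these by zero over the other components of $\widetilde Z\cap\{\rho<s+\frac1q\}$. By \eqref{eqrank}, some nontrivial linear combination $\chi$ vanishes on the level $\rho=s+\frac1{2q}$. By Mayer--Vietoris, its restriction to $\{\rho\le s+\frac1{2q}\}$ extends to a class on $\widetilde Z$. So $\chi$ vanishes on every loop in $Z_s$. This contradicts the independence of the $\chi_l$ on $\Lambda(s)$.
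\end{proof}

\end{document}
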